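\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Prop}[Def]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cG}{\mathcal G}
\newcommand{\bH}{\mathbf H}\newcommand{\bK}{\mathbf K}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ip}[2]{\langle #1\mid #2\rangle}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pf}{\noindent{\it Proof\/}: }
\newcommand{\qed}{\hfill$\Box$\medskip}
\begin{document}
\title{Reflection Symmetry and the Continuum Limit\\ of Lattice Gauge Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
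\maketitle

\begin{abstract}
We study ergodic random fields on $\Z^d$, $d\ge4$, which are reflection
positive for every mirror of the lattice. We prove that the two-point
function of a local observable controls all its higher correlations, with
constants that do not depend on the model. A power bound on the two-point
function, with exponent less than $9$, then suffices for a subsequential
scaling limit which satisfies all the Wightman axioms. The result applies to
four-dimensional Wilson gauge theory for every compact Lie group of positive
dimension. There it gives non-zero Wightman limits of the action density, in
infinite volume. Unless the lattice theory is gapless at all weak couplings,
one of these limits differs from that of free gluons. We do not prove a mass
gap, or that the limit interacts.
\end{abstract}

\section{Introduction}

The objects of this paper are states $\av{\cdot}$ of lattice systems on
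$\Z^d$, $d\ge4$, with three properties:
\begin{enumerate}
\item[i)] invariance under the isometries of $\Z^d$;
\item[ii)] reflection positivity for every mirror, coordinate or diagonal;
\item[iii)] ergodicity under translations.
\end{enumerate}

Reflection positivity was introduced by Osterwalder and Schrader \cite{OS} in
order to construct relativistic quantum fields. Jorgensen and \'Olafsson
\cite{JO} developed its group-theoretic side, the passage from a unitary
representation of a Lie group to one of the dual group. To obtain fields from
a lattice model one needs two more things: bounds on correlations of all
orders which are uniform in the lattice spacing, and a continuous symmetry
group. We show that, given a bound on the two-point function, reflection
positivity supplies both.

Let $O$ be a bounded real observable, supported in $[-R,R]^d$ for an integer
$R\ge1$, and invariant under the symmetries fixing the origin. Write $O_x$ for
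its translates. We call $O$ a {\em field of range $R$ and size $K$} if
\begin{equation}\label{size}
\Big\langle\prod_{x\in S}|O_x|\Big\rangle\le K^{|S|}
\quad\text{for all finite }S\subset\Z^d .
\end{equation}
One may always take $K=\|O\|_\infty$. Put $G(t)=\av{O_0O_{te_0}}$.

\begin{Thm}\label{A}
For every integer $p\ge1$ there is $C=C(d,R,p)$ with the following property.
If $m_i\ge R$ are integers, and $|x_i^0-x_j^0|\ge m_i+m_j$ for $i\ne j$, then
\[
|\av{O_{x_1}\cdots O_{x_n}}|\le\prod_{i=1}^nb(m_i),\qquad
b(m)=\frac C{m^p}\Big(K+\max_{R\le j\le m}j^pG(2j)^{1/2}\Big).
\]
\end{Thm}

Since $p$ is arbitrary, the term $K$ disappears in any scaling limit with
polynomial renormalization. Throughout, $Q_E$ is the spectral projection of
the Hamiltonian for $[0,E]$.

\begin{Thm}\label{B}
Let $O^k$ be fields of range $R$ and size $\ell_k^{\,q}$, in states satisfying
{\rm i)--iii)}, where $\ell_k\to\infty$. Suppose that, for some $\alpha>0$,
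\[G_k(t)\le C(\ell_k/t)^\alpha,\qquad 2R\le t\le\ell_k .\]
Then, along a subsequence, the limits
$S_n(x_1,\dots,x_n)=\lim_k\av{\prod_iO^k_{\lfloor\ell_kx_i\rfloor}}$ exist for
all $n$ and all points with distinct time coordinates. They are the Schwinger
functions of a hermitian tempered field $\phi$ with a unique vacuum, and
$\|Q_E\phi(0)Q_E\|\le C'(1+E)^{\alpha/2}$. If $\alpha<9$, then $\phi$ is a
scalar field satisfying all the Wightman axioms.
\end{Thm}

The main example is the following. Let $\cG\subset U(N)$ be a compact Lie
group of positive dimension. Wilson's theory has variables $U_e\in\cG$ on the
links of $(\frac12\Z)^4$, and action $\beta\sum_{\mathsf p}a_{\mathsf p}$,
where $a_{\mathsf p}=\Re\tr(1-U_{\mathsf p})$ for a plaquette $\mathsf p$. By
a {\em phase} we mean a Gibbs measure, at some $\beta\ge1$, which is invariant
and ergodic under $\Z^4$. Phases exist for every $\beta$. Take the centered
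action density
\[O=\beta\sum_{\mathsf p\ni0}(a_{\mathsf p}-\av{a_{\mathsf p}}).\]
Fix $8<\alpha<9$. An integer $\ell\ge2$ is {\em admissible} if
$\ell^\alpha G(\ell)\ge1$ and $t^\alpha G(t)\le2\ell^\alpha G(\ell)$ for
$2\le t\le\ell$.

\begin{Thm}\label{C}
\begin{enumerate}
\item[\rm1)] For any sequence of phases and any admissible $\ell_k\to\infty$,
a subsequence of $G_k(\ell_k)^{-1/2}O$ converges, as in Theorem \ref{B}, to a
scalar Wightman field on $\R^4$ with $S_2(0,e_0)=1$.
\item[\rm2)] Every sequence of phases with $\beta_k\to\infty$ has admissible
scales $\ell_k\to\infty$.
\item[\rm3)] Either $t^\alpha G(t)$ is unbounded in every phase at all large
$\beta$, so that all these phases are gapless; or one of the limits in
{\rm1)}, with $\beta_k\to\infty$, satisfies $S_2(0,x)\le2|x|^{-\alpha}$ for
all $x\neq0$.
\end{enumerate}
\end{Thm}

For free gluons $S_2(0,x)=|x|^{-8}$. Hence in the second case of 3), which is
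the one expected for $SU(N)$, the limit is taken beyond the scales at which
the free approximation holds. So infrared decay on the lattice, with no
uniformity in $\beta$, produces such a continuum theory. This falls short of
the problem posed in \cite{JW}; see Remark \ref{open}.

Here is the plan. Diagonal mirrors give the logarithm of the transfer operator
a spectrum condition and a finite speed of propagation (Sections 2 and 3). It
follows that averages of bounded local operators over large regions are almost
scalar at bounded energy (Section 4). We apply this to a resolvent of the
squared field. If the field were small in the vacuum, it would be small in an
open set on most of any vector of bounded energy, and hence small everywhere
(Section 5). Sections 6 and 7 treat scaling limits and gauge theory.

For ferromagnets, the reduction to the two-point function is due to Glimm and
Jaffe \cite{GJ74} and Newman \cite{New}. It rests on correlation inequalities
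which are not available for non-abelian gauge fields. Ultraviolet results for
four-dimensional gauge theory, in finite volume or with an infrared cutoff,
were obtained by renormalization group methods in \cite{Bal,MRS}. Complete
constructions have been announced, for instance in \cite{FS}; we neither use
nor assess them. For reflection positivity on the lattice see
\cite{FILS,OSe,KZ}. Diagonal mirrors were recently used to prove rotation
invariance for spin models \cite{Qiu,Rot}, and our Proposition \ref{gibbs}
adapts \cite[Prop.~7.2]{Rot} to gauge fields. Section 4 is related to the
harmonic analysis of local operators in \cite{Buc,BW,Her}. Bounded functions
of fields with energy bounds are studied in \cite{DSW}, and the finite
covariance used in Section 6 is a notion from \cite{BEG}.

\section{Preliminaries}

Let $\Gamma$ be the group of isometries preserving $\Z^d$, and let $\tau_x$
denote translation. The mirrors of $\Gamma$ are the hyperplanes
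$n\cdot x\in\frac12|n|^2\Z$, with $n=\pm e_i$ or $n=\pm e_i\pm e_j$. The
precise meaning of i)--iii) is as follows.

\begin{Def}\label{state}{\rm
A {\em reflection positive state} is a probability space with a measure
preserving action of $\Gamma$, together with unital $*$-algebras
$\cA(S)\subset L^\infty$, $S\subset\R^d$. These increase with $S$, they satisfy
$\gamma\cA(S)=\cA(\gamma S)$, and each of their elements lies in $\cA(S)$ for
some bounded $S$. We require:
\begin{enumerate}
\item[RP1)] $\av{\theta\bar F\cdot F}\ge0$ if $\theta\in\Gamma$ is a
reflection and $F$ belongs to a closed half-space bounded by its mirror.
\item[RP2)] The translations act ergodically.
\end{enumerate}}
\end{Def}

Let $\theta$ be the reflection in $n\cdot x=0$. The form in (RP1) on
$\cA(n\cdot x\ge0)$ defines a Hilbert space $\bH_n$, and $\Omega$ is the class
of $1$. For $a\in\Z^d$ with $n\cdot a\ge0$, and
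$V\in\cA(0\le n\cdot x\le n\cdot a)$, put $V^aF=V\tau_aF$. This map has the
formal adjoint $(\tau_{a'}\theta\bar V)^{a'}$, where $a'=-\theta a$. Let $X$ be
$V^a$ followed by its formal adjoint. The next lemma is the usual multiple
reflection bound; compare \cite[Lemma 3.1]{JO} and \cite[Ch.~10]{GJ}.

\begin{Lemma}\label{mult}
If $\limsup_J|\ip F{X^JF}|^{1/2J}\le b$ for all $F$, then $V^a$ induces an
operator of norm at most $b$ on $\bH_n$.
\end{Lemma}

\pf For $J=2^k$, repeated use of the Schwarz inequality gives
$\|V^aF\|^2\le\|F\|^{2-2/J}\ip F{X^JF}^{1/J}$.\qed

For $V=1$ we get commuting normal contractions $\pi_n(a)$, with
$\pi_n(a)^*=\pi_n(-\theta a)$. They are unitary if $n\cdot a=0$. By (RP1) for
the mirror $n\cdot x=\frac12|n|^2$, we have $\pi_n(n)\ge0$. By (\ref{size}),
$M_n=(O_{Rn})^{2Rn}$ is selfadjoint of norm at most $K$. A product
$O_{y_1}O_{y_2}\cdots$ with $n\cdot(y_{i+1}-y_i)\ge2R|n|^2$ is represented by
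\begin{equation}\label{word}
M_n\,\pi_n(y_2-y_1-2Rn)\,M_n\cdots .
\end{equation}
For $n=e_0$ we omit the subscript. We write $T=\pi(e_0)=e^{-H}$, with
$H=\infty$ on $\ker T$, and $\pi(e_j)=e^{-iP_j}$ with $|P_j|\le\pi$. Put
$M_{[m]}=T^{m-R}MT^{m-R}$. Then $\|M_{[m]}\Omega\|^2=G(2m)$, and $G(t)$ is
nonnegative and decreasing for $t\ge2R$. By (\ref{word}), Theorem \ref{A}
follows from
\begin{equation}\label{goal}
\|M_{[m]}\|\le b(m).
\end{equation}

\begin{Lemma}\label{cone}
Let $n,a$ be mirror normals at angle $\pi/4$. Every $z$ in the spectrum of
$A=\pi_n(a)$ satisfies $2|\Im z|\le1-|z|^2$ and $|1-z|\le C(1-|z|)$, with an
absolute constant $C$.
\end{Lemma}

\pf We have $\ip{A^mF}{A^jF}=\av{\tau_{m\theta a}\theta\bar F\cdot\tau_{ja}F}$
and $\theta a\perp a$. For $j\ge j_0(F)$, a mirror with normal $a$ separates
the two factors, whatever $m$ is. The expression is then a matrix element of
$\pi_a(a)^{j-j_0}$ between vectors of norm at most $\|F\|_\infty$ which do not
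depend on $j$. So, for a polynomial $f=\sum f_mz^m$,
\[\|A^{j_0}f(A)F\|^2\le\|F\|_\infty^2\,\sum|f_m|\,\max_{[0,1]}|f| .\]
Apply this to high powers of $f$. On the spectrum of $A$ we find
\[|f(z)|^2\le\max_{|\zeta|\le1}|f(\zeta)|\,\max_{[0,1]}|f| .\]
By approximation we may take $f=w^{\pm i}$, with $w=(1-rz)/(1+rz)$ and $r<1$.
This gives $|\arg w|\le\pi/4$, and $r\to1$ proves the first inequality. The
choice $f=2-z$ excludes a neighborhood of $-1$, and the second inequality
follows.\qed

In particular $|\sin P_j|\le\sinh H$, and $|P_j|\le2H$ where $H$ is small.
Vectors fixed by $T$ are therefore fixed by all translations, so by (RP2) they
are multiples of $\Omega$. Thus $T^m$ converges strongly to the projection on
$\Omega$. The same holds in each coordinate direction, whence
\begin{equation}\label{mix}
\av{F\,\tau_xF'}\to\av F\av{F'}\qquad(|x|\to\infty).
\end{equation}

\section{Locality on the Lattice}

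Given commuting $H,P_1,\dots,P_{d-1}$, we write $U(t,x)=e^{i(tH-x\cdot P)}$,
$B(y)=U(y)BU(y)^*$ and $B(f)=\int f(y)B(y)\,dy$. Here $y=(t,x)\in\R^d$. For a
function $h$ on $\R^d$ put $h_L(t,x)=L^{1-d}h(t,x/L)$.

\begin{Def}{\rm
A {\em cutoff field} with constants $\kappa,c,(L_N)$ is a selfadjoint
contraction $\Phi$ on a Hilbert space $\bK$, together with bounded commuting
selfadjoint $H,P_j$ and a unit vector $\Omega$, such that:
\begin{enumerate}
\item[F1)] $|P_j|\le2H$ and $H\Omega=0$.
\item[F2)] $\|[\Phi(t,x),\Phi]Q_\kappa\|\le L_N(1+|x|)^{-N}$ for $|t|\le c|x|$
and all $N$.
\item[F3)] Let $W=\Phi(f_1)\cdots\Phi(f_n)$, where the $f_i$ are Schwartz
functions with time frequencies in $[-\kappa/n,\kappa/n]$. If $h\in C_c^\infty$
and $\int h=1$, then $Q_\kappa W(h_L)Q_\kappa\to\ip\Omega{W\Omega}Q_\kappa$
weakly as $L\to\infty$.
\end{enumerate}}
\end{Def}

Return to the lattice, with $K=1$. Let $\Lambda>0$ be small. Choose a real even
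Schwartz function $f_0$ on $\R$ such that $0\le\hat f_0\le1$, $\hat f_0=1$ on
$[-\Lambda/8,\Lambda/8]$, and $\hat f_0=0$ outside $[-\Lambda/4,\Lambda/4]$. On
$\bK=Q_{2\Lambda}\bH$ define
\[
\Phi_1=Q_{2\Lambda}T^{-R}MT^{-R}Q_{2\Lambda},\qquad
\Phi=\int f_0(t)\Phi_1(t,0)\,dt .
\]

\begin{Prop}\label{loc}
For a suitable $\Lambda$, a constant multiple of $\Phi$ is a cutoff field. All
constants depend only on $d$ and $R$.
\end{Prop}

\pf (F1) follows from Lemma \ref{cone}. For (F2), first let $x\in\Z^{d-1}$. By
symmetry we may assume that $x_1=\max|x_j|=D$, and that $D$ is large.

{\em Step 1: differences in Euclidean time.} For integers $|t|\le D/4$ let
\[Y(t)=(O_{De_0}O_{(D+t)e_0+x})^{2De_0}.\]
Let $\Delta$ be the forward difference in $t$. We claim that within this range
\begin{equation}\label{diff}
\|\Delta^jY(t)\|\le(C_1j/D)^j .
\end{equation}
Apply Lemma \ref{mult}. The expectation $\ip F{X^JF}$ contains a column of $2J$
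copies of the differenced observable, every second one reflected in time.
Compute it in $\bH_n$, with $n=e_0+e_1$. The values of $n\cdot y$ at
consecutive fields differ by at least $3D/4$. We absorb $F$, and a bounded
number of copies at each end, into two vectors whose norms are bounded in $J$.
Put $A=\pi_n(e_0)$. By (\ref{word}), each remaining copy contributes, apart
from contractions, the $j$th difference in $t$ of
\[A^{D-4R+t}M_nA^{D-4R-t}\]
or of the same expression with $-t$ for $t$. This difference is a sum of $2^j$
terms $\pm A^u(A-1)^iM_n(A-1)^{j-i}A^v$ with $u,v\ge D/2$. By Lemma \ref{cone},
$\|A^u(A-1)^i\|\le(Ci/D)^i$. This proves (\ref{diff}).

{\em Step 2: one polynomial approximates both orderings.} With $M_x=M(0,x)$,
put
\begin{align*}
F_+(z)&=Q_\Lambda T^{-R}MT^{z-2R}M_xT^{-z-R}Q_\Lambda,&&\Re z>2R,\\
F_-(z)&=Q_\Lambda T^{z-R}M_xT^{-z-2R}MT^{-R}Q_\Lambda,&&\Re z<-2R.
\end{align*}
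These functions are holomorphic, of norm at most $Ce^{\Lambda|\Re z|}$. At
integers $t$ they agree with $F(t)=Q_\Lambda T^{-D}Y(t)T^{-D}Q_\Lambda$. Let
$k=\lfloor\eta D\rfloor$, and let
\[I(z)=\sum_{j=0}^{2k}\binom{z+k}j\Delta^jF(-k)\]
be the polynomial interpolating $F$ at $-k,\dots,k$. For $|z|\le4k$ the
binomial coefficient is at most $(7ek/j)^j$. Fix a small absolute constant
$\eta$. Then (\ref{diff}) gives $\|I(z)\|\le2e^{2\Lambda D}$ for $|z|\le4k$.

On $\{\pm\Re z>2R,\ |z|<4k\}$ the function $F_\pm-I$ is bounded by
$Ce^{2\Lambda D}$. It vanishes at the integers $k/2\le\pm t\le k$. Rescaled by
$k$, this region tends to a half-disc. By Hopf's lemma, its Green function with
pole at any of these zeros is at least a constant times $\epsilon$ when
$\pm\Re z=\epsilon k$ and $|z|\le3k$. Here $0<\epsilon\le1/2$ is fixed and $k$
is large. Summing over the zeros, we obtain at such points
\begin{equation}\label{approx}
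\|F_\pm(z)-I(z)\|\le Ce^{2\Lambda D-c_1\epsilon k},
\end{equation}
with an absolute constant $0<c_1\le1$. Take $\epsilon=c_1/2$.

{\em Step 3: real time.} For an entire function $\psi$, rapidly decreasing in
horizontal strips, set
\[
J(\psi)=\int_{\Im\tau=3R}\psi(\tau)F_+(-i\tau)\,d\tau
-\int_{\Im\tau=-3R}\psi(\tau)F_-(-i\tau)\,d\tau .
\]
If $\psi=f_0(\cdot-t)$, intermediate energies above $2\Lambda$ contribute
nothing, as one sees by moving the contours to infinity. For the other energies
the contours can be moved to $\R$. Therefore
\[J(f_0(\cdot-t))=Q_\Lambda[\Phi_1,\Phi(t,x)]Q_\Lambda .\]
Let $|t|\le k$ and $w=(\tau-t)^2/k$, and take
$\psi(\tau)=f_0(\tau-t)e^{-w}\sum_{j<N}w^j/j!$. On the two contours the new
factor is $1+O(|w|^N)$. So $J(\psi)-J(f_0(\cdot-t))=O(k^{-N})$.

In $J(\psi)$ move the contours to $\Im\tau=\pm\epsilon k$. The parts with
$|\Re\tau-t|\ge k$ are $O(e^{C\Lambda D+\epsilon^2k-k})$. On the remaining
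parts replace $F_\pm$ by $I$. By (\ref{approx}) the error is
$O(e^{C\Lambda D-\epsilon^2k})$. Cauchy's theorem for $\psi(\tau)I(-i\tau)$
leaves the two vertical sides of a rectangle, and these are again
$O(e^{C\Lambda D+\epsilon^2k-k})$. Now fix $\Lambda$ so small that all these
terms decay exponentially in $D$. We have shown that
$Q_\Lambda[\Phi_1,\Phi(t,x)]Q_\Lambda=O(D^{-N})$ for $|t|\le k$.

Averaging with $f_0$ replaces $\Phi_1$ by $\Phi$, for $|t|\le k/2$. Since
$\Phi$ changes the energy by at most $\Lambda/4$, we get (F2) for integer $x$,
with $\kappa=\Lambda/2$. Momenta on $\bK$ are small. Hence, by Poisson
summation, there is a fixed Schwartz function $\varsigma$ with
\begin{equation}\label{interp}
\Phi(t,x)=\sum_{x'\in\Z^{d-1}}\varsigma(x-x')\Phi(t,x'),\qquad x\in\R^{d-1}.
\end{equation}
This extends (F2) to real $x$.

{\em Step 4: clustering.} For $\xi,\xi'\in Q_\kappa\bH$ and $x,x_i\in\Z^{d-1}$,
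consider
\[
e^{-\kappa\sum z_i}\ip{T^{-R}\xi}
{M_{x+x_1}T^{z_1-2R}M_{x+x_2}\cdots M_{x+x_n}T^{-R-\sum z_i}\xi'} .
\]
These functions of $z$ are holomorphic for $\Re z_i>2R$, and uniformly bounded.
At integer points, (\ref{mix}) shows that as $|x|\to\infty$ they converge to
$\ip\xi{\xi'}$ times the same function formed with $\xi=\xi'=\Omega$. A bounded
holomorphic function on a half-plane is determined by its values at the
integers. So the convergence holds everywhere. Integrate against the test
functions as at the start of Step 3, and use (\ref{interp}) and dominated
convergence. This gives
$Q_\kappa W(t,x)Q_\kappa\to\ip\Omega{W\Omega}Q_\kappa$ weakly as
$|x|\to\infty$, and (F3) follows.\qed

\section{A Basic Lemma}

\begin{Lemma}\label{virial}
Let $Y,A,D$ be bounded selfadjoint operators with $e^YD+De^Y=i[e^Y,A]$. Then
\[2\|e^{-Y/2}De^{-Y/2}\|^2\le\|e^{-Y}[D,A]e^{-Y}\| .\]
\end{Lemma}

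\pf Let $\mu$ be in the spectrum of $e^{-Y/2}De^{-Y/2}$. There is a sequence of
vectors $v$ with $\|e^Yv\|=1$ and $(D-\mu e^Y)v\to0$. Up to terms which tend to
zero,
\[
\ip v{i[D,A]v}=\mu\ip v{i[e^Y,A]v}=2\mu\Re\ip{e^Yv}{Dv}=2\mu^2 .
\]
This proves the lemma.\qed

In the rest of this section we view a cutoff field at a large scale $\ell$.
That is, we replace $(H,P)$ by $(\ell H,\ell P)$, and $U$ and $Q_E$ refer to
the new generators. We assume that $\phi=Z\Phi$ satisfies
\begin{equation}\label{H}
0<Z\le B\ell^p,\qquad\|Q_E\phi Q_E\|\le B(1+E)^p\quad(E\ge0).
\end{equation}
Constants may depend on $d,p,B$ and the constants of the cutoff field, but not
on $\ell$. Decompose $H$ into unit intervals and apply the Schur test. This
gives, for Schwartz functions $f$ and $j\ge0$,
\begin{equation}\label{schur}
\|(1+H)^j\phi(f)(1+H)^{-j-p}\|\le|f|_j ,
\end{equation}
where $|\cdot|_j$ is a Schwartz seminorm. We call $f$ {\em band limited} if
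$\hat f\in C_c^\infty$, and we write $f^\gamma=\gamma^{-d}f(\cdot/\gamma)$.

\begin{Lemma}\label{comm}
There is $C_0$ such that, for Schwartz functions $f,g$, for
$\ell^{-1}\le\gamma\le1$, $E\le\kappa\ell$ and $|x|\ge C_0(1+|t|)$,
\[\|[\phi(f^\gamma)(t,x),\phi(g^\gamma)]Q_E\|\le
C_{N,f,g}(1+E)^{2p}(\gamma/|x|)^N .\]
\end{Lemma}

\pf Split both test functions smoothly at radius $c'|x|$, with $c'$ small. By
(F2), the two inner parts contribute $O(\ell^{2p}(\ell|x|)^{-N})$ for every
$N$. Each seminorm of an outer part is $O((\gamma/|x|)^N)$ for every $N$, and
each seminorm of an inner part is bounded by a fixed power of $1/\gamma$. Apply
(\ref{schur}) to the terms which contain an outer part.\qed

Fix $h\ge0$ in $C_c^\infty(\R^d)$ with $\int h=1$.

\begin{Lemma}[Basic Lemma]\label{basic}
Let $V=V^*$ and $\|V\|\le\ell^q$. Suppose that for some $b\ge1$ and
$\epsilon\ge0$, and all $(t,x)$,
\begin{equation}\label{hyp}
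\|[V(t,x),V]e^{-H/2}Q_{\kappa\ell/2}\|\le
b^2\Big(1+\frac{|x|}{1+|t|}\Big)^{-d}+\epsilon^2 .
\end{equation}
Then, for $\ell\ge\ell_0(E,q)$ and all $L\ge1$,
\[\|Q_E(V(h_L)-V(h_{2L}))Q_E\|\le C_E(bL^{-1/4}+\epsilon L^{5/4}).\]
\end{Lemma}

\pf The spatial integral of $h-h_2$ vanishes at each time. So
$h_L-h_{2L}=L\sum_{j\ge1}\partial_j(g_j)_L$ with real $g_j\in C_c^\infty$. Fix
$j$, write $g=g_j$, and put
\[\sigma=1+\ell^{-1/2}\log L,\qquad Y=\sigma(H\pm P_j/4).\]
By (F1), $\sigma H/2\le Y\le3\sigma H/2$. Define
\[D=i\ad Y\;V(g_L),\qquad A=\ad Y\coth(\tfrac12\ad Y)\;V(g_L).\]
Here a function $m(\ad Y)$ acts as a Fourier multiplier on the test function.
Thus $m(\ad Y)V(g_L)=V(a_L)$, where
$\hat a(\omega,k)=m(\sigma(\omega\pm k_j/4L))\hat g(\omega,k)$. For both of our
multipliers $a$ is real, and its Schwartz seminorms are bounded by powers of
$\sigma$. The identity $(e^u+1)u=(e^u-1)u\coth(u/2)$ shows that $Y,A,D$ satisfy
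the assumption of Lemma \ref{virial}.

Integrate (\ref{hyp}) against the two test functions. Above the energy
$\kappa\ell/2$, use $\|V\|\le\ell^q$ instead. We obtain
\[
\|[D,A]e^{-Y}\|\le C\sigma^C
\big(b^2L^{1-d}+\epsilon^2+\ell^{2q}e^{-\sigma\kappa\ell/4}\big).
\]
For large $\ell$ the last term is at most $L^{1-d}$ for all $L\ge1$, and
$\sigma^Ce^{3\sigma E/2}\le C_EL^{1/4}$. Lemma \ref{virial} now gives
\[\|Q_EDQ_E\|\le C_EL^{1/4}(bL^{(1-d)/2}+\epsilon).\]
The operators $D$ for the two signs differ by $\pm\frac\sigma2V(\partial_jg_L)$.
Multiply by $L$, sum over $j$, and use $d\ge4$.\qed

\begin{Cor}\label{poly}
Let $W$ be a fixed polynomial in operators $\phi(f)$ with band limited $f$.
For $\ell\ge\ell_0(W,E)$ and $L\ge1$,
\[\|Q_E(W(h_L)-\ip\Omega{W\Omega})Q_E\|\le C_{W,E}L^{-1/4}.\]
\end{Cor}

\pf We may assume that $W=W^*$. Each factor changes the energy by a bounded
amount. So (\ref{schur}) and Lemma \ref{comm} give (\ref{hyp}) with
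$\epsilon=0$. Sum the Basic Lemma over $L,2L,4L,\dots$, and identify the limit
by (F3).\qed

\section{The Energy Bound}

\begin{Thm}\label{energy}
For a cutoff field put $\lambda(r)=\|e^{-rH}\Phi e^{-rH}\|$. For every integer
$p\ge1$ and every $r\ge1$,
\[r^p\lambda(r)\le C\Big(1+\sup_{1\le s\le r}s^p\|e^{-sH}\Phi\Omega\|\Big).\]
The constant depends only on $d,p,\kappa,c$ and $(L_N)$.
\end{Thm}

\pf Choose $\ell\in[1,r]$ which maximizes $\ell^p\lambda(\ell)$. We may assume
that this maximum is at least $1$, and that $\ell$ exceeds a constant to be
fixed last. It suffices to find a constant $\gamma\in(0,1]$ with
\begin{equation}\label{want}
\lambda(\ell)\le C\|e^{-\gamma\ell H}\Phi\Omega\| .
\end{equation}
Pass to the scale $\ell$, and put $\phi=\Phi/\lambda(\ell)$. By maximality,
(\ref{H}) holds with $B=e^2$. Also $\|e^{-H}\phi e^{-H}\|=1$ and
$\|e^{-H/2}\phi e^{-H/2}\|\le2^p$. Hence there are $E=E(p)$ and unit vectors
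$\xi,\psi\in Q_E\bK$ with $|\ip\xi{\phi\psi}|\ge1/3$.

Fix a band limited $\chi$ such that $\hat\chi=1$ on all energy-momentum
transfers which (F1) allows within $Q_E\bK$. Then
$\ip\xi{\phi(\chi)\psi}=\ip\xi{\phi\psi}$, and $\|\phi(\chi)^*\xi\|\le C_1$ by
(\ref{schur}). Put $\eta=(6C_1)^{-2}$. We shall choose further constants in the
order
\[L_0,\quad\delta,\quad\gamma,\quad L_1,\quad
\text{the lower bound on }\ell .\]

{\em Step 1: a bounded operator which is almost local.} Take a real band
limited $f$ with $\hat f=1$ near $0$, and put $A=\phi(f^\gamma)$. Define
\[
w(t,x)=1_{|x|\le1}\int_{-2}^2\frac{ds}{\pi\gamma\cosh((t-s)/\gamma)},\qquad
\mathcal N=(A^2)(w),\qquad u=\frac\delta{\delta+\mathcal N}.
\]
The integral of $w$ does not depend on $\gamma$. For small $\gamma$ we have
$w\ge1/2$ on $\mathcal O=\{|t|<1,\ |x|<1\}$. Note that
\begin{equation}\label{u}
0\le u\le1,\qquad1-u\le\mathcal N/\delta,\qquad u\mathcal Nu\le\delta .
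\end{equation}
The real part of $w(t-z,x)$ is nonnegative for $|\Im z|\le\gamma$. So
$e^{izH}\mathcal Ne^{-izH}$ has nonnegative real part in this strip, and
$\|e^{izH}ue^{-izH}\|\le1$ there. Cauchy's estimate gives
$\|(\ad H)^ju\|\le j!\gamma^{-j}$. Consequently
\begin{equation}\label{smooth}
\|(1+H)^mu(1+H)^{-m}\|\le C_m\gamma^{-m}.
\end{equation}

There are constants $m$ and $C_2$, independent of $\gamma$ and $N$, such that
for $|x|\ge C_2(1+|t|)$
\begin{equation}\label{NN}
\|[\mathcal N(t,x),\mathcal N](1+H)^{-m}\|\le C_N(\gamma/|x|)^N+C/\ell .
\end{equation}
Indeed, above the energy $\kappa\ell/2$ we use $\|\mathcal N\|\le C\ell^{2p}$.
Below this energy we expand into commutators of two operators $A$. If both time
integration variables are at most a small multiple of $|x|$, Lemma \ref{comm}
applies. The remaining part of $w$ has mass $O(e^{-c'|x|/\gamma})$. By
(\ref{schur}), the other factors $A$ cost only fixed powers of $1+H$ and
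$1/\gamma$.

Now use the identity
\[[u(y),u]=\delta^{-2}u(y)u\,[\mathcal N(y),\mathcal N]\,uu(y),\]
together with (\ref{smooth}), and (\ref{NN}) for $N>2m+d$. If $\gamma$ is small
in terms of $\delta$, then for $|x|\ge C_2(1+|t|)$
\[\|[u(t,x),u]e^{-H/2}\|\le|x|^{-d}+C_{\delta,\gamma}/\ell .\]
For other $(t,x)$ the commutator has norm at most $2$. So $u$ satisfies
(\ref{hyp}) with $\epsilon^2=C_{\delta,\gamma}/\ell$, and with a constant $b$
which is {\em independent of $\delta$ and $\gamma$}.

{\em Step 2: if $A\Omega$ is small, a translate of $u$ almost fixes $\psi$.}
Let $L_1=2^jL_0$. Apply the Basic Lemma to $u$ between $L_0$ and $L_1$. Then use
(\ref{u}), and Corollary \ref{poly} for $A^2$. This gives
\[
\ip\psi{(1-u(h_{L_0}))\psi}\le CL_0^{-1/4}+C\epsilon L_1^{5/4}
+\frac C\delta\big(\|A\Omega\|^2+C_\gamma L_1^{-1/4}\big).
\]
Choose $L_0$ so that the first term is at most $\eta/4$. This choice does not
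involve $\delta$ or $\gamma$. Once these are given, choose $L_1$, and then the
lower bound on $\ell$, so that the two terms containing $L_1$ are each at most
$\eta/4$. Suppose now that
\begin{equation}\label{small}
C\delta^{-1}\|A\Omega\|^2\le\eta/4 .
\end{equation}
Since $h\ge0$ and $(1-u)^2\le1-u$, there is $y\in\operatorname{supp}h_{L_0}$
with $\|\psi-u(y)\psi\|^2\le\eta$.

{\em Step 3: for small $\delta$ this is impossible.} Consider the distribution
\[\mu(g)=\ip\xi{A(g)u(y)\psi}.\]
It has the following properties.
\begin{enumerate}
\item[a)] By (\ref{schur}), $|\mu(g)|\le\|\phi(f^\gamma*g)^*\xi\|$ is bounded by
a fixed Schwartz seminorm of $g$.
\item[b)] By (F1), and since $\xi\in Q_E\bK$, its Fourier transform is supported
in a fixed translate of a closed convex cone containing no line.
\item[c)] For small $\gamma$ we have $A(\chi)=\phi(\chi)$. So
$|\mu(\chi)|\ge\frac13-C_1\sqrt\eta=\frac16$.
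\item[d)] If $g$ is supported in $y+\mathcal O$, then by (\ref{u})
\[|\mu(g)|^2\le2\|g\|_2^2\ip{u(y)\psi}{\mathcal N(y)u(y)\psi}\le
2\delta\|g\|_2^2 .\]
\end{enumerate}
The point $y$ lies in a compact set which does not depend on $\delta$. Suppose
distributions satisfying a)--d) existed for arbitrarily small $\delta$. Then a
weak limit would be non-zero, would satisfy b), and would vanish on an open set.
This contradicts the uniqueness theorem for boundary values of functions
holomorphic in a tube \cite[Thm.~2-17]{SW}, as in the Reeh--Schlieder argument.

Fix $\delta$ so small that no such distribution exists. Then (\ref{small}) is
false, so $\|A\Omega\|$ is bounded below. Since
$\|A\Omega\|\le C\|e^{-\gamma H}\phi\Omega\|$, this is (\ref{want}).\qed

\noindent{\it Proof of Theorem \ref{A}\/}: We may assume that $K=1$. Apply
Theorem \ref{energy} to the field of Proposition \ref{loc}. The operators
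$M_{[m]}$ and $T^m\Phi T^m$ have the same compression to $Q_{\Lambda/8}\bH$. So
$\|M_{[m]}\|\le\lambda(m)+Ce^{-m\Lambda/8}$. Next,
$\Phi\Omega=\hat f_0(H)T^{-R}M\Omega$. Hence
$\|e^{-sH}\Phi\Omega\|^2\le G(2\lfloor s\rfloor)$ for $s\ge R$, and this norm is
bounded for $s\le R$. This proves (\ref{goal}).\qed

\section{Scaling Limits and Lorentz Invariance}

This section proves Theorem \ref{B}. Fix an integer $p>\max(q,\alpha/2)$. Let
$\phi_k$ be the operator $\Phi$ of Section 3 formed from $O^k$, viewed at the
scale $\ell_k$. Using (\ref{goal}) with $m$ comparable to $\ell_k/E$, we get
\[\|Q_E\phi_kQ_E\|\le C(\ell_k^{\,q-p}E^p+E^{\alpha/2}),\qquad E\ge1 .\]
So (\ref{H}) holds uniformly in $k$. By (\ref{schur}), the distributions
$\ip\Omega{\phi_k(y_1)\cdots\phi_k(y_n)\Omega}$ converge along a subsequence to
tempered distributions $W_n$. These are positive and translation invariant. They
define a hermitian field $\phi$ on a separable Hilbert space, with cyclic vector
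$\Omega$ \cite{SW}.

\begin{Lemma}\label{limit}
The field $\phi$ has the following properties.
\begin{enumerate}
\item[\rm1)] $|P_j|\le H$ and $\|Q_E\phi(0)Q_E\|\le C(1+E)^{\alpha/2}$.
\item[\rm2)] $[\phi(t,x),\phi(0)]=0$ for $|t|<c|x|$.
\item[\rm3)] $\ker H=\mathbb C\Omega$.
\item[\rm4)] The lattice correlations converge to its Schwinger functions.
\end{enumerate}
\end{Lemma}

\pf 1) follows from $|\sin P_j|\le\sinh H$ and $|P_j|\le 2H$ on the lattice, and
from the bound above. Here we use that polynomial vectors with energy in a given
open interval are limits of lattice vectors with energy in the same interval.
2) follows from (F2), since the normalization grows only polynomially in
$\ell_k$.

For 3), let $W$ be a band limited polynomial with $\ip\Omega{W\Omega}=0$. We have
$W(h_L)\Omega=\hat h(H,LP)W\Omega$. By Corollary \ref{poly}, which is uniform in
$k$, the projection of $W\Omega$ on $\ker H$ has norm $O(L^{-1/4})$ for every
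$L$. So this projection vanishes.

For 4), insert $\Phi$ in (\ref{word}). The error is $O(\ell_k^{\,nq}e^{-c\ell_k})$.
What remains is the Laplace transform of the $k$th distribution. It converges,
because the Fourier transforms are supported in a fixed cone.\qed

Assume now that $\alpha<9$. Let $B_\eta$ be the boost in the $(0,1)$ plane.

\begin{Lemma}\label{finite}
$W_n\circ B_\eta=\sum_{|j|\le n\alpha/2}e^{j\eta}W_{n,j}$, where $j$ runs over
integers.
\end{Lemma}

\pf By lattice symmetry, $S_n$ also exists at points with distinct
$x^1$-coordinates, and it is invariant under rotation by $\pi/2$. Let $r_\vartheta$
be rotation in the $(0,1)$ plane. Take a configuration $x$ such that the
projections of the differences $x_i-x_j$ to this plane are non-zero, and no two
are orthogonal. For each real $\vartheta$, either the $x^0$-coordinates or the
$x^1$-coordinates of $r_\vartheta x$ are distinct. So
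$g(\vartheta)=S_n(r_\vartheta x)$ is defined.

Locally, and up to a rotation by $\pi/2$, $g$ is the vacuum expectation of a
product of fields and of operators
\[\exp(-s\cos(a)H-is\sin(a)P_1),\qquad s>0,\quad a=a_0+\vartheta,\quad|a|<\pi/2,\]
multiplied by fixed unitary translations. If $\vartheta$ is given an imaginary
part $\eta$, the modulus of this operator is at most
$\exp(-s\cos(\Re a)e^{-|\eta|}H)$, because $|P_1|\le H$. By Lemma \ref{limit},
$g$ extends to overlapping vertical strips, with the bound $Ce^{n\alpha|\eta|/2}$.
Thus $g$ is entire and periodic, and it is a trigonometric polynomial of degree at
most $n\alpha/2$.

It follows that $\prod_j(\partial_\vartheta-ij)$ annihilates $S_n$ on an open set.
This equation continues to the tube and to its boundary values, where it is the
assertion.\qed

By analyticity in $\eta$, the energy-momentum spectrum and the support of the
commutator are invariant under $B_\eta$.

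\begin{Lemma}\label{two}
$W_2$ is invariant under $B_\eta$.
\end{Lemma}

\pf Let $\rho$ be the spectral measure of $\phi(0)\Omega$, and let $B_\eta$
multiply $k_\pm=k_0\pm k_1$ by $e^{\pm\eta}$. Then
$\rho(B_\eta S)=\sum_je^{j\eta}\rho_j(S)$. Suppose that $\rho$ is not invariant.
By the symmetry $k_1\to-k_1$, the largest $J$ with $\rho_J\ne0$ is positive. The
measure $\rho_J$ is a limit of positive measures, so it is positive.

We first show that $J\ge8$. The trigonometric polynomial
$g(\vartheta)=S_2(0,r_\vartheta e_0)$ is even. It has degree $J$, and its leading
coefficient is $\int e^{-k_0}d\rho_J>0$. Use (\ref{word}) with $n=e_0+e_1$, and
write the spectral variable of $\pi_n(e_0)$ as $e^{-\zeta/\ell_k}$. Lemma
\ref{cone} gives in the limit
\[S_2(0,ae_0+be_1)=\int_{|\arg\zeta|\le\pi/4}e^{-a\zeta-b\bar\zeta}\,d\nu(\zeta),
\qquad a,b>0,\]
with $\nu\ge0$. (The values at $a=b$ bound the tails of the lattice measures.) For
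$\vartheta=\pi/4+i\eta$, the numbers $\cos\vartheta$ and $\sin\vartheta$ are
conjugate, with arguments in $(-\pi/4,\pi/4)$. Hence $g(\pi/4+i\eta)\ge0$. Letting
$\eta\to\infty$ gives $e^{iJ\pi/4}=1$, so $J\ge8$.

The support of $\rho$ is boost invariant and lies in $\{|k_j|\le k_0\}$. So it
meets $\{k_+=0\}$ only in a ray, which $B_\eta$ contracts for $\eta>0$. Since
$\rho_J(B_\eta S)=e^{J\eta}\rho_J(S)$, this ray is a null set for $\rho_J$. Choose
$0\le f\in C_c^\infty(k_+>0)$ with $\rho_J(f)>0$, and put $f_\eta=f\circ B_{-\eta}$.
Then $\rho(f_\eta)\ge c'e^{J\eta}$ for large $\eta$.

Now rotate $f_\eta$ in the $(1,2)$ plane. By the proof of Lemma \ref{finite} for
this plane, its $\rho$-integral is a nonnegative trigonometric polynomial in the
angle, of degree at most $\alpha$. Its mean is therefore at least $c''e^{J\eta}$.
On the support of $f_\eta$ we have $k_0\asymp k_1\asymp e^\eta$ and $|k_2|\le C$. So
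the rotational mean of $f_\eta$ is at most $Ce^{-\eta}1_{k_0\le Ce^\eta}$. It
follows that
\[e^{(J+1)\eta}\le C\rho(k_0\le Ce^\eta)\le C'e^{\alpha\eta}.\]
This contradicts $\alpha<9$.\qed

\noindent{\it Proof of Theorem \ref{B}\/}: Consider the fields
$\phi^\eta=\phi\circ B_\eta$, with the generators $H^\eta,P^\eta$ of
$U\circ B_\eta$. They satisfy $|P_j^\eta|\le H^\eta$, and Lemma \ref{limit}, 2)
with the same $c$. By Lemma \ref{two}, they all have the same two-point function.
Since $H^\eta\ge e^{-|\eta|}H$, they satisfy the energy bound of Lemma
\ref{limit}, with a constant $C_\eta$. We shall use Theorem \ref{energy} to remove
the dependence on $\eta$.

The rays $\{P^\eta=0,\ H^\eta>0\}$ are disjoint for different $\eta$. So outside a
countable set of $\eta$ we have $\ker P^\eta=\mathbb C\Omega$. Fix such an $\eta$.
Take a real $f$ such that $\hat f$ is smooth, is supported in the ball of radius
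$1/4$, and equals $1$ near $0$. For small $a>0$ use the generators
$aH^\eta,aP^\eta$. Compress $\phi^\eta(f^a)$ to the subspace where $aH^\eta\le1$,
and divide it by a large fixed multiple of $C_\eta a^{-\alpha/2}$.

The result is a cutoff field with $\kappa=1/4$, and with constants independent of
$\eta$ and $a$. Indeed, (F2) follows as in Lemma \ref{comm}; the inner parts now
commute exactly. For (F3), locality lets us commute $W(h_L)$ past any fixed
polynomial as $L\to\infty$, and $W(h_L)\Omega\to\ip\Omega{W\Omega}\Omega$ because
$\ker P^\eta=\mathbb C\Omega$.

Apply Theorem \ref{energy} with $r=1/(aE)$. For $E\ge1$ and small $a$ it gives
\[\|Q_E^\eta\phi(0)Q_E^\eta\|\le C(C_\eta a^{p-\alpha/2}E^p+E^{\alpha/2}).\]
Let $a\to0$. The resulting bound does not depend on $\eta$. By (\ref{schur}),
$W_n\circ B_\eta$ is bounded in $\eta$ on each product of test functions. By Lemma
\ref{finite} it is constant.

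The same holds for boosts in the other coordinate directions, and these generate
the Lorentz group. Parts 1) and 2) of Lemma \ref{limit} now give the relativistic
spectrum condition, and commutativity at all spacelike separations.\qed

\section{Wilson's Gauge Theory}

In this section we give links length $1$. The lattice of the preceding sections is
then $2\Z^4$, and all its mirrors pass through sites. The algebra $\cA(S)$ consists
of the bounded functions of finitely many links in $S$. A measure is {\em periodic}
if it is invariant under a sublattice of finite index.

The next result is modelled on \cite[Prop.~7.2]{Rot}, which treats spin models. We
take from there the idea that two layers determine a Gibbs state.

\begin{Prop}\label{gibbs}
Every phase is a reflection positive state.
\end{Prop}

\pf {\em Step 1: a Gibbs measure is determined by its law on the slab
$0\le x^0\le1$.} Suppose the law is known on a slab $0\le x^0\le m$, with $m\ge1$.
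A link $e$ in the layer $x^0=0$ lies in exactly one plaquette which leaves the slab.
Let $v_e\in\cG$ be the holonomy along the other three sides of this plaquette. Let
$\Sigma_e$ be the sum of the corresponding holonomies for the other plaquettes at
$e$.

Let $Y$ consist of the links of the slab other than $e$, and finitely many
$v_{e'}$. The conditional density of $U_e$ given $Y$ is
\[
U\mapsto e^{\beta\Re\tr U^*\Sigma_e}\int_\cG
\frac{e^{\beta\Re\tr U^*v}}{Z(\Sigma_e+v)}\,d\nu(v\mid Y),
\]
where $\nu$ is the conditional law of $v_e$ and $Z$ is the one-link normalization.
All Fourier coefficients of $e^{\beta\Re\tr}$ are positive, since every irreducible
representation occurs in a tensor product of copies of the defining representation
and its conjugate. So convolution with this function is injective, and the density
determines $\nu$.

By induction, the joint law of the slab and all the $v_e$ is determined. Gibbs
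measures are invariant under finitely supported gauge transformations. So the links
from layer $0$ to layer $-1$ are independent Haar variables, independent of these
data. Together with the $v_e$ they determine the links of layer $-1$. Repeat the
argument in both directions.

{\em Step 2: doubling a slab.} Let $\mu$ be a periodic Gibbs measure. Let $\Pi,\Pi'$
be parallel mirrors which differ by a period. Their translates cut the lattice into
slabs.

A diagonal mirror cuts some plaquettes into two paths, with holonomies $g,g'$. For
each such plaquette write
\[
e^{\beta\Re\tr g^*g'}=\text{const}\int
e^{\sqrt\beta\Re\tr z^*g}\,e^{\sqrt\beta\Re\tr z^*g'}\,d\gamma(z),
\]
where $\gamma$ is the standard Gaussian measure on matrices. Adjoin $z$, with the
resulting conditional law, as a variable located on the mirror. Now every term of
the action belongs to a closed slab.

Take the law of the slab between $\Pi$ and $\Pi'$. Join it to its successive mirror
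images as a Markov chain, so that the two sides of each mirror are conditionally
independent given the variables on it. Let $\nu$ be the resulting law of the links.
It is periodic, it is symmetric and reflection positive for $\Pi$, and it agrees
with $\mu$ on the slab.

The chain has the same mean action as the extended measure $\mu$. Let $s$ denote
entropy per unit area. The entropy of the chain per slab is $s(\text{slab})-s(\Pi)$.
The entropy of $\mu$ per slab is at most this number, because conditioning decreases
entropy. Finally, integrating out the variables $z$ cannot increase the free energy.
So the free energy of $\nu$ is at most that of $\mu$. Periodic Gibbs measures are
exactly the periodic minimizers of the specific free energy \cite[Thm.~15.39]{Geo}.
Hence $\nu$ is a Gibbs measure.

{\em Step 3.} For a coordinate mirror, Step 1 gives $\nu=\mu$. Thus every periodic
Gibbs measure is symmetric and reflection positive for all coordinate mirrors. In
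particular, it is invariant under $2\Z^4$.

For a diagonal mirror $n\cdot x=0$, let $\nu_m$ be obtained from the slab
$0\le n\cdot x\le4m$, where $m$ is a multiple of the period. By what we have just
proved, both $\mu$ and $\nu_m$ are invariant under $2\Z^4$. They agree on the slab,
and hence also on its translate $|n\cdot x|\le2m$. Letting $m\to\infty$ proves
symmetry and (RP1) for this mirror. (RP2) holds by the definition of a phase.\qed

\begin{Lemma}\label{moments}
The field $O$ has range $1$ and size $K=K(\cG)$ in every phase. Moreover,
$\av{e^{\beta a_{\mathsf p}/2}}\le K$ for every plaquette.
\end{Lemma}

\pf The partition function of a box $\mathcal B$, with free boundary conditions,
satisfies
\[\log Z_{\mathcal B}(\beta)=-|\mathcal B|\big(\tfrac32\dim\cG\,\log\beta+O(1)\big)
+O_\beta(|\partial\mathcal B|),\qquad\beta\ge\tfrac12 .\]
To see this, set the time-like links equal to $1$. For the upper bound, drop the
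spatial plaquettes. For the lower bound, keep the spatial links within
$\beta^{-1/2}$ of $1$. (A much finer result is in \cite{Cha}.) By the Gibbs property,
\[\Big\langle\exp\frac\beta2\sum_{\mathsf p\subset\mathcal B}a_{\mathsf p}\Big\rangle
\le\frac{Z_{\mathcal B}(\beta/2)}{Z_{\mathcal B}(\beta)}e^{O_\beta(|\partial\mathcal B|)}
\le C^{|\mathcal B|}e^{O_\beta(|\partial\mathcal B|)}.\]
Put $X_x=\exp(\frac\beta2\sum_{\mathsf p\ni x}a_{\mathsf p})$, and let $S$ be a finite
subset of a coset of $2\Z^4$. Apply Lemma \ref{mult} in the four coordinate directions
in turn. This bounds $\av{\prod_SX_x}^{1/|S|}$ by the corresponding quantity for
arbitrarily large boxes, and hence by a constant. Since $|O_x|\le CX_x$, both claims
follow.\qed

\begin{Lemma}\label{gauss}
For phases with $\beta_k\to\infty$, we have $\sup_{t\ge2}t^\alpha G_k(t)\to\infty$ for
every $\alpha>8$.
\end{Lemma}

\pf Pass to a subsequence such that $G_k\to G_\infty$ pointwise. It suffices to show
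that $\limsup t^8|G_\infty(t)|>0$.

Take a large cube $\mathcal B$ centered at $0$. Fix the gauge on a spanning tree which
restricts to a spanning tree of the boundary. Every link is then a product of boundedly
many conjugates of plaquette variables. By Lemma \ref{moments}, the variables
$\sqrt\beta(U_e-1)$ converge along a subsequence, with all their moments, to a random
Lie algebra valued $1$-form. Let $F$ be its exterior derivative. Then
$\beta a_{\mathsf p}\to\frac12|F_{\mathsf p}|^2$.

Given the boundary links, the limiting density is proportional to
$\exp(-\frac12\sum|F_{\mathsf p}|^2)$. Therefore $F=F'+F''$, where $F'$ is a standard
Gaussian in the space of derivatives of interior $1$-forms, and $F''$ is orthogonal to
this space and independent of $F'$. The form $F''$ is closed and coclosed in the
interior, so its components are harmonic. Their moments are bounded independently of
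$\mathcal B$. By the gradient estimate for harmonic functions, $F''$ becomes constant
near $0$, in $L^4$, as $\mathcal B$ grows. Its covariance does not depend on the tree.
By lattice symmetry, this covariance becomes a multiple of the identity on the six
orientations.

Let $\mathcal B$ grow along a subsequence. We obtain constants $m,v$ such that
\[
G_\infty(t)=\frac{\dim\cG}2\sum_{\mathsf p,\mathsf q}C(\mathsf p,\mathsf q)^2
+m\sum_{\mathsf p\parallel\mathsf q}C(\mathsf p,\mathsf q)+v .
\]
Here $\mathsf p\ni0$ and $\mathsf q\ni2te_0$, and $C$ is the kernel of the projection
onto exact $2$-forms. For two plaquettes of orientation $\mu\nu$ its symbol is
$(s_\mu+s_\nu)/\sum s_i$, where $s_i=\sin^2(k_i/2)$.

Integrate over $k_0$ by residues. All entries of $C$ are $O(t^{-4})$, and those between
a spatial plaquette and its time translate are comparable to $t^{-4}$. So the first sum
is comparable to $t^{-8}$. In the second sum the numerator of the symbol is
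\[16\sum_{\mu<\nu}(1-s_\mu)(1-s_\nu)(s_\mu+s_\nu).\]
At the pole $\sum s_i=0$ this equals $-16(2\sum s_i^2+\sum s_i^3)$. So the second sum is
comparable to $-t^{-6}$. The three terms have different orders of decay, and they cannot
cancel.\qed

\noindent{\it Proof of Theorem \ref{C}\/}: 1) By Lemma \ref{moments}, the normalized
field has size at most $K\ell_k^{\alpha/2}$. Admissibility gives the two-point bound.
Apply Proposition \ref{gibbs} and Theorem \ref{B}.

2) By Lemma \ref{gauss}, we can choose $t_k$ with $t_k^\alpha G_k(t_k)\to\infty$. Let
$\ell_k$ maximize $t^\alpha G_k(t)$ on $[2,t_k]$. Then $\ell_k$ is admissible for large
$k$, and $\ell_k\to\infty$ because $G_k\le K^2$.

3) If the first alternative fails, there are phases with $\beta_k\to\infty$ in each of
which $t^\alpha G_k(t)$ is bounded. Choose $\ell_k$ at which this function reaches half
of its supremum. As in 2), these scales are admissible for large $k$ and tend to
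infinity. The bound $G_k(t)/G_k(\ell_k)\le2(\ell_k/t)^\alpha$ now holds for all $t\ge2$.
It passes to the limit, and rotation invariance completes the proof.\qed

\begin{Rem}\label{open}{\rm
The factor $2$ in the definition of admissibility can be replaced by any larger
constant. Suppose that the lattice Hamiltonians have gaps $m_k$, and that there are
admissible scales $\ell_k\to\infty$ with $m_k\ell_k$ bounded below. Then the limit has a
mass gap, since the spectral condition passes to the limit. So for a massive Wightman
limit it remains to prove a lattice gap and one inequality for the two-point function.
We prove neither. We also do not show that the limit is independent of the subsequence,
or that it differs from every Wick polynomial in generalized free fields.}
\end{Rem}

\end{document}
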